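\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\df}{\operatorname{def}}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}

\title{On problems of Ore and Erd\H{o}s: Cycle lengths, degree and girth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f(d,g)$ be the least number of distinct cycle lengths in a graph with minimum degree at least $d$ and girth at least $g$. Erd\H{o}s conjectured that $f(d,g)=\Omega(d^{\lfloor (g-1)/2\rfloor})$, and Sudakov and Verstra\"ete proved this. We obtain the exact form of their theorem: for every $\ell\ge2$ and all large $d$,
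\[f(d,2\ell+1)\ge 1+(d-1)+\dots+(d-1)^\ell-\ell,\]
with equality if and only if there is a generalized $(\ell+1)$-gon of order $d-1$. For $g\in\{5,6,7,8,11,12\}$ this determines $f(d,g)$ asymptotically, and exactly whenever $d-1$ is a large prime power. We also show that, for fixed $g$ and large $d$, every such graph has a cycle whose length is at least the Moore bound. For $g\in\{6,8,12\}$ and infinitely many $d$, this gives the exact answer to a problem going back to Ore. The proofs rest on an idea of Keevash, Sudakov and Verstra\"ete, that graphs close to the Moore bound are pseudorandom.
\end{abstract}

\section{Introduction}

The \emph{girth} and the \emph{circumference} of a graph $G$ are the least and the greatest element of the set $\cL(G)$ of its cycle lengths. It is classical that a graph of minimum degree $d\ge2$ has circumference at least $d+1$ and at least $d-1$ cycle lengths. If it has no triangle, then its circumference is at least $2d$. The graphs $K_{d+1}$ and $K_{d,d}$ show that these bounds are sharp. They are also the smallest graphs with their degree and girth.

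For larger girth, the basic lower bound on the number of vertices is the \emph{Moore bound}. Write $q=d-1$ and $m=1+q+\dots+q^\ell$. A graph with minimum degree at least $d$ and girth at least $g$ has at least $M(d,g)$ vertices, where
\[M(d,2\ell+1)=m+(1+q+\dots+q^{\ell-1}),\qquad M(d,2\ell+2)=2m.\]
The graphs attaining the second bound are the incidence graphs of \emph{generalized $(\ell+1)$-gons of order $q$}, that is, the $d$-regular bipartite graphs of girth $2\ell+2$ with $m$ vertices in each part. They exist when $\ell\in\{2,3,5\}$ and $q$ is a prime power \cite{Tits}. For $q\ge2$ they exist for no other $\ell\ge2$ \cite{FH}.

In 1967 Ore \cite{Ore} began the study of the least circumference of a graph with given minimum degree and girth; see \cite{Zh,EM} for later bounds. Erd\H{o}s, Faudree, Rousseau and Schelp \cite{EFRS} studied the least number of cycle lengths. We write $f(d,g)$ for the minimum of $|\cL(G)|$ over graphs with minimum degree at least $d$ and girth at least $g$. Erd\H{o}s conjectured that $f(d,2\ell+1)=\Omega(d^\ell)$, and the case $\ell=2$ was proved in \cite{EFRS}. Sudakov and Verstra\"ete \cite{SV} proved the whole conjecture, even for average degree, by showing that average degree $48(D+1)$ forces $D^\ell/8$ cycle lengths. This gives the order of magnitude in both problems when $\ell\in\{2,3,5\}$. As far as we know, $f(d,g)$ has not been determined asymptotically for any $g\ge5$. In this paper we solve both problems exactly at the parameters of the known generalized polygons of large order.

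\subsection{Main results}

Our first theorem gives the leading constant and the approximate structure of graphs with few cycle lengths. An \emph{end-block} of $G$ is a block containing at most one cut vertex of $G$.

\begin{thm}\label{stability}
Fix $\ell\ge2$, and let $G$ have minimum degree at least $d$ and girth at least $2\ell+1$. Then $|\cL(G)|\ge(1-o(1))d^\ell$ as $d\to\infty$. If $|\cL(G)|\le M(d,2\ell+1)$, then every end-block of $G$ either has $(1+o(1))d^\ell$ vertices, or is bipartite with $(1+o(1))d^\ell$ vertices in each part. In particular, for $\ell\in\{2,3,5\}$,
\[f(d,2\ell+1)\sim f(d,2\ell+2)\sim d^\ell.\]
\end{thm}

From this we derive the exact result.

\begin{thm}\label{exact}
Let $\ell\ge2$, let $d$ be sufficiently large in terms of $\ell$, and put $m=1+(d-1)+\dots+(d-1)^\ell$. Every graph $G$ with minimum degree at least $d$ and girth at least $2\ell+1$ satisfies
\[|\cL(G)|\ge m-\ell.\]
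If equality holds, then every end-block of $G$ is the incidence graph of a generalized $(\ell+1)$-gon of order $d-1$. Every such incidence graph attains equality.
\end{thm}

Thus $f(d,2\ell+1)=f(d,2\ell+2)=m-\ell$ when $\ell\in\{2,3,5\}$ and $d-1$ is a large prime power. For example, $f(d,5)=f(d,6)=d^2-d-1$ for these $d$.

\subsection{Circumference}

For Ore's problem we show that the Moore bound holds for the length of a longest cycle.

\begin{thm}\label{circ}
Let $g\ge5$ and let $d$ be sufficiently large in terms of $g$. Every graph with minimum degree at least $d$ and girth at least $g$ contains a cycle of length at least $M(d,g)$.
\end{thm}

This is sharp when $g\in\{6,8,12\}$ and $d-1$ is a prime power. The closest earlier result that we know is due to Haslegrave, Hu, Kim, Liu, Luan and Wang \cite{crux}. It implies that $C_4$-free graphs of minimum degree $d$ have circumference at least $(1-o(1))d^2$, which is the case $g=5$ up to a factor $1-o(1)$. For $g\ge6$, the earlier bounds known to us lose a constant factor.

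\subsection{Methods}

The key idea is taken from the work of Keevash, Sudakov and Verstra\"ete \cite{KSV} on Tur\'an numbers of cycles. They showed, by counting closed walks, that a nearly extremal graph without short even cycles is pseudorandom (see also \cite{DSS}). A few steps from any vertex reach a set of linear size, and pseudorandomness joins two such sets. They used this to turn a stability theorem into an exact one. We follow that scheme, and Section~\ref{sec:pseudo} adapts their argument.

Two new difficulties arise. Our graphs may have any number of vertices, so a nearly extremal subgraph has to be found first. We also need cycles of all lengths up to the number of vertices, whereas \cite{KSV} needs one cycle of bounded length. For the first difficulty we pass to an expander in the manner of Koml\'os and Szemer\'edi \cite{KSz}, at a scale chosen as in \cite{crux}. Inside it we use arguments modelled on those of Friedman and Krivelevich \cite{FK} and of Letzter, Methuku and Sudakov \cite{LMS}, depth-first search as in \cite{BKS}, and a device for adjusting lengths in the spirit of Liu and Montgomery \cite{LM}. For the second we use P\'osa's rotations \cite{Posa}, closing the cycle by the interval method of \cite{KS,HKS}.

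\subsection{Organization}

Section~\ref{sec:sketch} outlines the argument for girth five, and Section~\ref{sec:walks} collects the results we quote. In Section~\ref{sec:exp} we find an expander and count its cycle lengths. Section~\ref{sec:pseudo} establishes pseudorandomness, and Section~\ref{sec:paths} uses it to find paths of every length. Theorem~\ref{stability} is proved in Section~\ref{sec:stab}, and Theorems~\ref{exact} and~\ref{circ} in Section~\ref{sec:exact}. We end with some open questions.

\subsection{Notation}

Throughout, $\ell\ge2$ is fixed, $d\to\infty$, and implied constants depend only on $\ell$. We put
\[q=d-1,\qquad k=q^\ell,\qquad \omega=\log\log q,\qquad \eps=e^{-\sqrt\omega},\qquad \xi=\eps^{1/3}.\]
Note that $m$ and $M(d,2\ell+1)$ are both $(1+O(1/q))k$. The choice of $\eps$ ensures that, for all fixed $c,C>0$,
\[\eps^c=o(\omega^{-C}),\qquad \eps^{-C}=(\log q)^{o(1)},\qquad \exp(\eps^{-C})=q^{o(1)}.\]
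The letter $\delta$ denotes a positive quantity that is $O(\eps^c)$ for some constant $c>0$, not necessarily the same at each occurrence. Definitions involving $\delta$ or $\Omega(\cdot)$ refer to sequences of graphs with $d\to\infty$.

We write $e(A,B)$ for the number of pairs $(a,b)\in A\times B$ with $ab$ an edge, and $N_i(v)$ for the set of vertices at distance exactly $i$ from $v$. The \emph{deficiency} of a graph $H$ is
\[\df(H)=\sum_{v\in V(H)}\max\{q-\deg_H(v),0\}.\]

\section{Sketch proof for girth five}\label{sec:sketch}

Let $B$ be an end-block of a graph with minimum degree $d$, girth at least five and at most $d^2+1$ cycle lengths.

\subsection{Stability}

\step{1. Finding an expander.} A minimal subgraph $H$ satisfying a suitable density condition is an expander in which almost all degrees are at least $(1-o(1))d$. It cannot have many more than $d^2$ vertices, as large expanders have many cycle lengths.

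\step{2. Counting cycle lengths.} A flow argument shows that $H$ has an almost perfect fractional matching. We turn this into an almost spanning path, and close subpaths into cycles of prescribed lengths. If $H$ has $n$ vertices, we get about $n/2$ lengths when $H$ is bipartite and about $n$ otherwise. In both cases $H$ must be close to the relevant Moore bound.

\subsection{Exact result}

\step{1. Pseudorandomness.} It follows that $H$ is pseudorandom. Rotations then give paths between any two vertices with every length from six upwards that parity and the part sizes allow.

\step{2. Removing the rest of the block.} The Moore bound leaves room for very few further vertices that send most of their edges to $H$. Once these have been added, any remaining part of $B$ would contain a long cycle. Routing through that cycle would create too many new lengths.

\step{3. Conclusion.} So $B$ itself is pseudorandom, apart from its cut vertex. The exact Moore bound now counts its cycle lengths.

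\section{Counting walks}\label{sec:walks}

A walk is \emph{non-returning} if it never uses the same edge twice in succession. The next result is due to Alon, Hoory and Linial \cite{AHL}.

\begin{prop}\label{moore}
Let $G$ have $n$ vertices and average degree $r\ge2$.
\begin{itemize}
\item[(i)] If $G$ has girth at least $2\ell+\tau$, where $\tau\in\{1,2\}$, then $n\ge\tau(r-1)^\ell$.
\item[(ii)] If $G$ has minimum degree at least $2$, then it has at least $nr(r-1)^{j-1}$ non-returning walks of length $j$.
\end{itemize}
\end{prop}

By (i), every $n$-vertex graph of girth at least $2\ell+\tau$ satisfies
\begin{equation}\label{edges}
e(G)\le \tfrac n2\bigl((n/\tau)^{1/\ell}+1\bigr)\le n^{1+1/\ell}.
\end{equation}
If the girth exceeds $2\ell$, then the non-returning walks of length $\ell$ from a vertex are paths with distinct ends. This gives the exploration step used in \cite{KSV}.

\begin{lem}\label{explore}
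Suppose that $G$ has girth greater than $2\ell$ and that every vertex has at least $D\ge2$ neighbours in a set $Z$. Then every vertex $x$ is joined to at least $(D-1)^\ell$ vertices by paths of length $\ell$ whose vertices other than $x$ lie in $Z$.
\end{lem}

Finally, we use the bipartite case of a theorem of Gao, Huo, Liu and Ma \cite[Theorem 1.2]{GHLM}.

\begin{prop}\label{admissible}
Let $x,y$ be distinct vertices of a $2$-connected bipartite graph in which all other vertices have degree at least $s+1$. Then there are $s$ paths from $x$ to $y$ whose lengths form an arithmetic progression with difference $2$.
\end{prop}

\section{Cycle lengths in expanders}\label{sec:exp}

The aim of this section is the following approximate result.

\begin{prop}\label{approx}
Let $G$ have minimum degree at least $q$ and girth greater than $2\ell$. Then one of the following holds.
\begin{itemize}
\item[(i)] $G$ has at least $(1+\xi/5)k$ cycle lengths and circumference at least $(2+\xi/3)k$.
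\item[(ii)] $G$ has an induced subgraph $H$ on $n$ vertices, where $k/2\le n\le(2+\delta)k$, with minimum degree at least $q/3$ and $\df(H)\le\delta qk$. Moreover, $H$ has cycles of all even lengths in $[\eps k,n-\delta k]$, and of all lengths in this interval if it is not bipartite.
\end{itemize}
In particular, $G$ has circumference at least $k/3$.
\end{prop}

\subsection{Finding an expander}

For $0<\alpha\le1$, an $n$-vertex graph is an \emph{$\alpha$-expander} if every set $U$ of at most $n/2$ vertices has at least $\alpha|U|$ neighbours outside $U$.

\begin{lem}\label{core}
The graph $G$ has an induced subgraph $H$ on $n=\kappa k$ vertices, with $\kappa\ge1/2$, such that $H$ has minimum degree at least $q/3$, $\df(H)\le\eps qn$, and $H$ is an $\alpha$-expander for $\alpha=\frac{\eps}{60}(1+\kappa)^{-1/5}$.
\end{lem}

\begin{proof}
From each vertex draw arcs to $q$ of its neighbours, and let $a(S)$ be the number of arcs inside $S$. The function $\phi(x)=1-\eps(1+x/k)^{-1/5}$ is increasing, with values in $[1-\eps,1)$. Let $S$ be a minimal nonempty set with $a(S)\ge q|S|\phi(|S|)$; the set $V(G)$ satisfies this inequality. Put $H=G[S]$ and $n=|S|$.

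We have $\df(H)\le qn-a(S)\le\eps qn$, so $n\ge k/2$ by Proposition~\ref{moore}. By minimality, each vertex of $S$ meets at least $q\phi(n)$ arcs inside $S$. Its degree in $H$ is therefore at least $q\phi(n)/2\ge q/3$.

Let $U\subseteq S$ be nonempty with $|U|\le n/2$, and let $X$ be its set of neighbours in $S\sm U$. We may assume $|X|\le|U|/2$, so $|U\cup X|\le3n/4$. Every arc in $S$ lies in $U\cup X$ or in $S\sm U$, so minimality gives
\[n\phi(n)\le(|U|+|X|)\phi(3n/4)+(n-|U|)\phi(n).\]
Hence $|X|\ge(\phi(n)-\phi(3n/4))|U|$. Since $(1+\kappa)/(1+3\kappa/4)\ge12/11$ and $(12/11)^{1/5}>1+1/60$, this is at least $\alpha|U|$.
\end{proof}

For the rest of this section, $H$, $n$, $\kappa$ and $\alpha$ are as in Lemma~\ref{core}.

\begin{lem}\label{menger}
Any two sets $A,B\subseteq V(H)$ of size at least $s$ are joined by at least $\alpha s/4$ disjoint paths, each with at most $4n/(\alpha s)$ vertices and meeting $A\cup B$ only in its ends.
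\end{lem}

\begin{proof}
Suppose that a set $X$ with $|X|<\alpha s/2$ meets all paths from $A$ to $B$. Then $A\sm X$ and $B\sm X$ lie in disjoint unions of components of $H-X$. The smaller union has between $s/2$ and $n/2$ vertices, which contradicts expansion. By Menger's theorem there are at least $\alpha s/2$ disjoint paths. Fewer than $\alpha s/4$ of them have more than $4n/(\alpha s)$ vertices.
\end{proof}

\subsection{Large expanders}

The next lemma is a variant of a theorem of Friedman and Krivelevich \cite{FK}.

\begin{lem}\label{large}
If $\kappa>\eps^{-25}$, then $|\cL(H)|\ge3k$.
\end{lem}

\begin{proof}
A ball of radius $\ell$ in $H$ has at least $k/4^\ell$ vertices. By expansion, a ball of some radius $h=O(\alpha^{-1}\log\kappa)$ has more than $n/2$ vertices. So $H$ contains a tree $T$ of depth at most $h$ with $s=\lfloor\alpha n/8\rfloor$ vertices.

Run depth-first search in $H-V(T)$ until the sets of finished and unvisited vertices have equal size. There are no edges between these sets, and the stack is a path $P$. If $P$ had fewer than $s$ vertices, the finished set would have size between $3n/8$ and $n/2$ and fewer than $2s$ outside neighbours. This contradicts expansion, so $P$ has at least $s$ vertices.

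Lemma~\ref{menger} gives $\Omega(\alpha^2n)$ disjoint paths $Q_1,Q_2,\dots$ from $P$ to $T$, each of length $O(\alpha^{-2})$. Let their ends $p_1,p_2,\dots$ appear in this order on $P$. For $i\ge2$, the paths $Q_1$ and $Q_i$ form a cycle with a subpath of $P$ and a path in $T$. Its length is within $O(\alpha^{-2}\log\kappa)$ of the distance from $p_1$ to $p_i$ along $P$. Therefore
\[|\cL(H)|=\Omega(\alpha^4n/\log\kappa)=\Omega(\eps^4\kappa^{1/5}k/\log\kappa),\]
which exceeds $3k$.
\end{proof}

From now on we assume $\kappa\le\eps^{-25}$, so that $\alpha\ge\eps^7$.

\subsection{Fractional matchings}

A \emph{spread weighting} of a graph gives each edge $e$ a weight $w(e)\in[0,q^{-1/2}]$, in such a way that the \emph{load} $w(v)=\sum_{e\ni v}w(e)$ of each vertex is at most $1$. Its \emph{total load} is $W=\sum_vw(v)$.

\begin{lem}\label{flow}
The graph $H$ has a spread weighting with $W\ge\min\{(1-\xi)n,(2+\xi/2)k\}$.
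\end{lem}

\begin{proof}
Write $V=V(H)$. Form a network with two copies $v',v''$ of each vertex $v$. There are arcs of capacity $1$ from the source to each $v'$ and from each $v''$ to the sink. For each ordered pair $(u,v)$ of adjacent vertices there is an arc $u'v''$ of capacity $q^{-1/2}$. Take a maximum flow, of value $W$. Averaging it over $u'v''$ and $v'u''$ gives a spread weighting of total load $W$. A minimum cut gives sets $A,B\subseteq V$ with
\[W=|A|+|B|+q^{-1/2}e(V\sm A,V\sm B).\]
Put $I=V\sm(A\cup B)$ and $J=A\cap B$. Then
\[W\ge2|J|,\qquad |I|-|J|\ge n-W,\qquad e(I,V\sm J)\le2e(V\sm A,V\sm B)\le2n\sqrt q.\]

Suppose that $W<(1-\xi)n$, so that $|I|>|J|+\xi n$. The bound on the deficiency gives
\[e(I,J)\ge q|I|-2\eps qn\ge(1-2\xi^2)q|I|.\]
In particular $|J|\ge q/2$. Let $I'$ consist of the $\lceil(1+\xi)|J|\rceil$ vertices of $I$ with the most neighbours in $J$. The bipartite graph between $I'$ and $J$ has girth at least $2\ell+2$ and average degree at least $(1+\xi/2-O(\xi^2))q$. By Proposition~\ref{moore},
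\[(2+\xi+O(1/q))|J|\ge2\bigl(1+\ell\xi/2-O(\xi^2)\bigr)k.\]
As $\ell\ge2$, we get $|J|\ge(1+\xi/4)k$, and so $W\ge(2+\xi/2)k$.
\end{proof}

\begin{lem}\label{forest}
Suppose that a graph on at most $n$ vertices has a spread weighting of total load $W$. Then, for every $t\ge1$, it contains disjoint $t$-vertex paths covering at least $W-3t^2nq^{-1/4}$ vertices.
\end{lem}

\begin{proof}
Discard the vertices of load zero. Form disjoint sets $V_1,\dots,V_t$ by placing each vertex $v$, independently, in $V_i$ with probability $w(v)/t$ for each $i$. Fix $i<t$. Give each edge $uv$ between $V_i$ and $V_{i+1}$ the new weight $t\,w(uv)/(w(u)w(v))$, and let $L(u)$ be the resulting load at $u$.

Conditioned on $u\in V_i$, the load $L(u)$ has mean $1$ and variance at most $t\,w(u)^{-2}\sum_vw(uv)^2/w(v)$. By the Cauchy--Schwarz inequality,
\[\mathbb E\sum_{u\in V_i}|L(u)-1|\le\sum_u\Bigl(\sum_v\frac{w(uv)^2}{w(v)}\Bigr)^{1/2}\le\sqrt n\,\Bigl(q^{-1/2}\sum_{u,v}\frac{w(uv)}{w(v)}\Bigr)^{1/2}\le nq^{-1/4}.\]
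The same holds for $V_{i+1}$. Reducing the weights until all loads are at most $1$ leaves a fractional matching of size at least
\[|V_i|-2\sum_{u\in V_i}|L(u)-1|-\sum_{v\in V_{i+1}}|L(v)-1|.\]
A bipartite graph has a matching as large as any of its fractional matchings. So a maximum matching between $V_i$ and $V_{i+1}$ misses at most $3nq^{-1/4}$ vertices of $V_i$ in expectation. The union of these matchings contains, in expectation, at least $W/t-3tnq^{-1/4}$ disjoint paths from $V_1$ to $V_t$.
\end{proof}

\subsection{Connecting through a random set}

Put $\eta=\eps^{27}$ and $\gamma=\eta^{\ell+2}$. Then $\eta n\le\eps^2k$ and $\gamma n\le\eta^{\ell+1}k$.

\begin{lem}\label{connect}
Let $Z$ contain each vertex of $H$ independently with probability $\eta$. With probability $1-o(1)$, we have $|Z|\le2\eta n$, every vertex has at least $\eta q/4$ neighbours in $Z$, and the following hold.
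\begin{itemize}
\item[(a)] If $|A|,|B|\ge\gamma n$ and $|F|\le nq^{-1/20}$, then there is a walk from $A$ to $B$ of length at most $\frac12\log q$ with its interior in $Z\sm F$.
\item[(b)] If $x\ne y$ and $|F|\le\sqrt q$, then there is a path from $x$ to $y$ of length at most $\log q$ with its interior in $Z\sm F$.
\end{itemize}
\end{lem}

\begin{proof}
The first two claims follow from Chernoff's inequality. Let $N(A)$ be the set of vertices with a neighbour in $A$. Call $A_0$ a \emph{seed} if $|A_0|\le6n/q$ and $|N(A_0)|\ge\gamma n$.

We claim that every set $A$ with $|A|\ge\gamma n$ contains a seed. Start with $A_0=\emptyset$. While some vertex of $A$ has more than $q/6$ neighbours outside $N(A_0)$, add it to $A_0$. At the end, $|A_0|\le6n/q$ and every vertex of $A$ has at least $q/6$ neighbours in $N(A_0)$. If $|N(A_0)|<\gamma n$, then $N(A_0)$ and $\lceil\gamma n\rceil$ vertices of $A$ span a graph with $o(k)$ vertices and average degree at least $q/12$. This contradicts Proposition~\ref{moore}.

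For each pair of seeds $A_0,B_0$, Lemma~\ref{menger} gives at least $\alpha\gamma n/4$ disjoint paths from $N(A_0)$ to $N(B_0)$, each with at most $4/(\alpha\gamma)=o(\log q)$ vertices. Each path lies in $Z$ with probability at least $\eta^{4/(\alpha\gamma)}=q^{-o(1)}$, independently of the others. So, with probability at least $1-\exp(-nq^{-1/20})$, more than $nq^{-1/20}$ of them lie in $Z$. There are only $\exp(O(nq^{-1}\log q))$ pairs of seeds, and (a) follows by a union bound.

For (b), Lemma~\ref{explore} shows that each of $x$ and $y$ reaches at least $(\eta q/5)^\ell\ge\gamma n$ vertices by paths of length $\ell$ through $Z\sm F$. Join these two sets using (a), and take a path inside the resulting walk.
\end{proof}

\subsection{Cycles of prescribed length}

\begin{lem}\label{cycles}
If $H$ has a spread weighting of total load $W$, then $H$ has cycles of all even lengths in $[\eps k,W-\eps k]$. If $H$ is not bipartite, it has cycles of all lengths in this interval.
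\end{lem}

\begin{proof}
Choose disjoint sets $Z_1,Z_2,Z_3$, each with the properties in Lemma~\ref{connect}. If $H$ is not bipartite, let $Q$ be a shortest odd cycle, and otherwise let $Q$ be empty. Since $H$ has diameter at most $\log q$, the cycle $Q$ has length at most $2\log q+1$.

\step{1. A long path.} Deleting $Z_1\cup Z_2\cup Z_3\cup V(Q)$ reduces the total load by $O(\eta n)$. Apply Lemma~\ref{forest} to what remains, with $t=\lceil q^{1/10}\rceil$. We obtain disjoint paths, called \emph{pieces}, covering $W-O(\eta n)$ vertices. The \emph{head} and \emph{tail} of a piece are its first and last $\lceil\eta t\rceil$ vertices.

Run depth-first search on the pieces, keeping a set $F$ that is initially $V(Q)$. Suppose that the tail of the top piece of the stack can be joined to the head of an unvisited piece by a path of length at most $\log q$ with interior in $Z_1\sm F$. Then push the latter piece, and add the interior of the path to $F$. If there is no such path, pop the top piece and declare it finished. If the stack is empty, push any unvisited piece. At all times $|F|\le(n/t+3)\log q\le nq^{-1/20}$.

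Stop when the numbers of finished and unvisited pieces are equal. Since $F$ only grows, Lemma~\ref{connect}(a) shows that the tails of the finished pieces contain fewer than $\gamma n$ vertices. So the pieces outside the stack cover at most $2\gamma n/\eta\le2\eta n$ vertices. The pieces on the stack and their connecting paths contain a path that omits only vertices of heads and tails. We obtain a path $P=p_0p_1\dots$, disjoint from $Z_2\cup Z_3\cup V(Q)$, with at least $W-O(\eta n)\ge W-\eps k$ vertices.

\step{2. An adjustable path.} Put $T=\lfloor\sqrt q\rfloor$. The graph $H[Z_3\sm V(Q)]$ has a bipartite subgraph of minimum degree at least $\eta q/10$. Apply Proposition~\ref{admissible} to an end-block of this subgraph. This gives vertices $x,y$ joined within $Z_3\sm V(Q)$ by $T+1$ paths whose lengths form a progression with difference $2$.

In what follows, all connections are made through $Z_2$ by Lemma~\ref{connect}(b), with interiors avoiding $Q$ and each other. Connect $p_0$ to $x$. If $H$ is bipartite, put $u=y$. Otherwise, choose an edge $u'u$ of $Q$ and connect $y$ to $u'$. The two arcs of $Q$ from $u'$ to $u$ have lengths of opposite parity.

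In both cases we obtain a family of paths from $p_0$ to $u$ that meet $P$ only in $p_0$. For some $b\le3\eta n$, their lengths include every integer in $[b,b+T]$ if $H$ is not bipartite. If $H$ is bipartite, they include every integer in this interval with the parity forced by the bipartition.

\step{3. Closing the cycle.} Let $L\in[\eps k,W-\eps k]$, with $L$ even if $H$ is bipartite. Put $j=L-b-T$, so that $j\ge1$ and $p_j$ exists. Connect $p_j$ to $u$ by a path of length $\rho\le\log q$. Together with $p_0\dots p_j$, this forms a path from $p_0$ to $u$ of length $j+\rho$. The number $L-j-\rho=b+T-\rho$ lies in $[b,b+T]$, and it has the required parity if $H$ is bipartite. A path from Step 2 completes a cycle of length $L$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{approx}]
If $\kappa>\eps^{-25}$, then (i) holds by Lemma~\ref{large}. Otherwise apply Lemmas~\ref{flow} and~\ref{cycles}. If $W\ge(2+\xi/2)k$, the even cycles give (i), since $\eps=o(\xi)$. If not, then $(1-\xi)n\le W<(2+\xi/2)k$, and (ii) holds.
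\end{proof}

\section{Pseudorandomness}\label{sec:pseudo}

For $\tau\in\{1,2\}$, call a graph $H$ \emph{nearly Moore of type $\tau$} if it has girth at least $2\ell+\tau$, at most $(\tau+\delta)k$ vertices, minimum degree at least $q/3$, and $\df(H)\le\delta qk$. By Proposition~\ref{moore}, such a graph has $(\tau\pm\delta)k$ vertices and average degree $(1\pm\delta)q$.

Call a bipartite graph with parts $X,Y$ \emph{well-mixed} if it has girth greater than $2\ell$, at most $3k$ vertices and minimum degree $\Omega(q)$, and if
\begin{equation}\label{mix}
e(A,B)\ge\frac qk|A||B|-\delta qk\qquad\text{for all }A\subseteq X,\ B\subseteq Y.
\end{equation}
The next lemma is a form of the pseudorandomness theorem of \cite{KSV}. We need it for all $\ell$ and with an explicit error, so we give the proof.

\begin{lem}\label{spectral}
Let $F$ be a bipartite graph with parts $X,Y$, girth at least $2\ell+2$, $(2\pm\delta)k$ vertices and $\df(F)\le\delta qk$. Then $|X|,|Y|=(1\pm\delta)k$, and \eqref{mix} holds.
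\end{lem}

\begin{proof}
By \eqref{edges} we have $e(F)\le(1+\delta)qk$. With the bound on the deficiency, this gives $\sum_v\max\{\deg(v)-q,0\}\le\delta qk$. After deleting at most $\delta qk$ edges, we may assume that the maximum degree is at most $q$ and that $e(F)\ge(1-\delta)qk$. It follows that $|X|,|Y|=(1\pm\delta)k$.

A closed walk of length $2\ell+2$ is either a cycle or traces out a tree. At most $(4q)^{\ell+1}$ walks of the second kind start at a given vertex, as they make $\ell+1$ steps away from it. A walk of the first kind is determined by its first $\ell+1$ steps and its last step, since two vertices are joined by at most one path of length $\ell$. So at most $q^{\ell+2}$ of these start at a given vertex.

Let $\sigma_1\ge\sigma_2\ge\dots$ be the singular values of the $X\times Y$ adjacency matrix $\Phi$. Counting closed walks gives
\[2\sum_i\sigma_i^{2\ell+2}\le(2+\delta)k\bigl(q^{\ell+2}+(4q)^{\ell+1}\bigr)\le(2+\delta)q^{2\ell+2}.\]
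Let $u$ and $v$ be the constant positive unit vectors on $X$ and $Y$. Then $q\ge\sigma_1\ge u^{T}\Phi v\ge(1-\delta)q$, and so $\sigma_2\le\delta q$.

Write $\Phi=\sigma_1u_1v_1^T+E$, where $u_1,v_1$ are unit vectors and $\|E\|=\sigma_2$. The lower bound on $u^T\Phi v$ gives $\langle u,u_1\rangle\langle v,v_1\rangle\ge1-\delta$. With a suitable choice of signs, $\|u-u_1\|\le\delta$ and $\|v-v_1\|\le\delta$. Hence $\|\Phi-q\,uv^T\|\le\delta q$. Applying this to the indicator vectors of $A$ and $B$ gives \eqref{mix}.
\end{proof}

\begin{lem}\label{mixed}
Let $H$ be nearly Moore of type $\tau$, with $n$ vertices.
\begin{itemize}
\item[(i)] If $\tau=1$, then $V(H)$ has a partition into parts of sizes $\lceil n/2\rceil$ and $\lfloor n/2\rfloor$ such that the edges between them form a well-mixed graph. The parts containing any two given vertices can be prescribed.
\item[(ii)] If $\tau=2$, then every spanning bipartite subgraph of $H$ with the most edges is well-mixed, with parts of size $(1\pm\delta)k$.
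\end{itemize}
\end{lem}

\begin{proof}
(i) The bipartite double cover of $H$ has girth at least $2\ell+2$ and satisfies the hypotheses of Lemma~\ref{spectral}. So the inequality in \eqref{mix} holds for all $A,B\subseteq V(H)$. In a random partition of the required kind, with high probability every vertex has at least $q/7$ neighbours in each part.

(ii) By Proposition~\ref{moore}(ii), some vertex $v$ starts at least $(1-\delta)qk$ non-returning walks of length $\ell+1$. As the girth is at least $2\ell+2$, their last edges are distinct and join $N_\ell(v)$ to $N_{\ell+1}(v)$. So a maximum bipartite subgraph omits at most $\delta qk$ edges of $H$. By maximality, its minimum degree is at least $q/6$. Now apply Lemma~\ref{spectral}.
\end{proof}

\section{Paths of every length}\label{sec:paths}

\begin{thm}\label{paths}
Let $\Gamma$ be well-mixed, with parts $X$ and $Y$.
\begin{itemize}
\item[(i)] Any $x\in X$ and $y\in Y$ are joined by paths of all odd lengths from $2\ell+1$ to $2\min\{|X|,|Y|\}-1$.
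\item[(ii)] Any distinct $x,x'\in X$ are joined by paths of all even lengths from $2\ell+2$ to $2\min\{|X|-1,|Y|\}$.
\end{itemize}
\end{thm}

With Lemma~\ref{mixed}(i), this has the following immediate consequence.

\begin{cor}\label{pan}
In an $n$-vertex nearly Moore graph of type $1$, any two distinct vertices are joined by paths of all lengths from $2\ell+1$ to $n-1$.
\end{cor}

\subsection{Rotations}

Let $P$ be a path with ends $a$ and $b$ in $\Gamma$, or in $\Gamma$ with one extra edge between $X$ and $Y$. Let $U$ be a set of interior vertices of $P$.

Suppose that $P'$ is a path on $V(P)$ with ends $a'$ and $b$. Suppose also that $w\in U$, that both edges of $P$ at $w$ belong to $P'$, and that $a'w$ is an edge of $\Gamma$ not in $P'$. A \emph{rotation with pivot $w$} adds $a'w$ and deletes the edge at $w$ on the side of $a'$. The new end is one of the two neighbours of $w$ on $P$. Let $S_j$ be the set of ends other than $b$ that can be reached from $P$ by at most $j$ rotations.

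\begin{lem}\label{rotate}
There is an integer $r=O(\omega)$, depending only on $q$ and $\ell$, with the following property. If every vertex of $\bigcup_jS_j$ has at least $D$ neighbours in $U$, then $|S_r|=\Omega(D^\ell)$.
\end{lem}

\begin{proof}
Put $s=|S_j|$, and let $N$ be the set of neighbours of $S_j$ in $U$. Every edge deleted in the first $j$ rotations has an end in $S_j$. So $w\in N$ can serve as the next pivot unless $w$ or one of its two neighbours on $P$ lies in $S_j$. Each new end arises from at most two pivots, so $|S_{j+1}|\ge(|N|-3s)/2$.

The sets $S_j$ and $N$ lie in opposite parts, so \eqref{edges} gives $sD\le(s+|N|)^{1+1/\ell}$. Put $\theta_j=D^\ell/|S_j|$. If $\theta_j\ge16^{\ell+1}$, then
\[|S_{j+1}|\ge\tfrac s2\bigl(\theta_j^{1/(\ell+1)}-4\bigr)\ge s\,\theta_j^{1/(2\ell+2)},\]
that is, $\theta_{j+1}\le\theta_j^{1-1/(2\ell+2)}$. As $\theta_0\le(3k)^\ell$, after $O(\omega)$ steps we have $\theta_j<16^{\ell+1}$.
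\end{proof}

\subsection{Spanning paths}

\begin{lem}\label{ham}
If $\Gamma$ is well-mixed and $|X|=|Y|$, then any $x\in X$ and $y\in Y$ are joined by a Hamilton path.
\end{lem}

\begin{proof}
By Lemma~\ref{explore}, every component of $\Gamma$ has $\Omega(k)$ vertices in each part. So $\Gamma$ is connected by \eqref{mix}.

Next, $\Gamma-x-y$ has a perfect matching. Otherwise, Hall's theorem gives a set $A$ in one part with fewer than $|A|$ neighbours. The set $B$ of its non-neighbours in the other part then has fewer than $|B|$ neighbours. Each of $A$ and $B$ spans, together with its neighbours, a graph of average degree $\Omega(q)$. So $|A|,|B|=\Omega(k)$ by Proposition~\ref{moore}, and this contradicts \eqref{mix}.

Add the edge $xy$ if it is absent; neighbourhoods will still refer to $\Gamma$. Call a path \emph{good} if it contains $xy$, it has an even number of vertices, and the vertices outside it have a perfect matching. The edge $xy$ is a good path. Let $P$ be a longest good path. If an end of a good path has a neighbour outside the path, we can extend the path by this neighbour and its partner in the matching. So both ends of any path on $V(P)$ containing $xy$ have all their neighbours in $V(P)$.

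We never use $x$ or $y$ as a pivot, so rotations preserve the edge $xy$. Lemma~\ref{rotate}, with all other interior vertices as pivots, gives $\Omega(k)$ ends. In particular $P$ has $\Omega(k)$ vertices. We now show that there is a cycle on $V(P)$ containing $xy$.

\step{1. Cleaning.} Split $P$ into $2r+2$ subpaths of nearly equal length, called \emph{intervals}. Each has $\Omega(k/\omega)$ vertices. Start with $C=V(P)$. For an interval $I$, let $I^*$ be the set of interior vertices of $I$, other than $x$ and $y$, whose two neighbours on $P$ both lie in $C$. As long as some vertex of $C$ has fewer than $q/\omega^2$ neighbours in some $I^*$, remove it from $C$ and update the sets $I^*$.

Suppose that $\lceil k/\omega^2\rceil$ vertices have been removed. Among them is a set $A$ of size $\Omega(k/\omega^3)$ whose vertices lie in one part and were removed because of the same interval $I$. At this moment $I^*$ still has $\Omega(k/\omega)$ vertices in the other part. So \eqref{mix} gives $e(A,I^*)=\Omega(|A|q/\omega)$. But the sets $I^*$ only shrink, so $e(A,I^*)<|A|q/\omega^2$, a contradiction. Hence the process ends with $|V(P)\sm C|=o(k)$.

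\step{2. Moving the ends into $C$.} By Lemma~\ref{rotate}, at most $r$ rotations move one end of $P$ into $C$. Apply the lemma again to the other end of the resulting path. We obtain a path $P'$ on $V(P)$ that contains $xy$, has both ends $a,b$ in $C$, and contains all but at most $2r$ edges of $P$. So two intervals $I$ and $J$ are still subpaths of $P'$. Let $I$ be the one nearer to $a$.

\step{3. Closing.} Apply Lemma~\ref{rotate} to $P'$ at the end $a$, with pivot set $I^*$. All ends that arise lie in $C$, so we may take $D=q/\omega^2$. We get a set $A$ of $\Omega(k/\omega^{2\ell})$ ends. These rotations rearrange only the vertices that precede the last vertex of $I$.

In the same way, rotations at $b$ with pivot set $J^*$ give a set $B$ of $\Omega(k/\omega^{2\ell})$ ends. They rearrange only the vertices that follow the first vertex of $J$. The two rearrangements can be made simultaneously. So every $a'\in A$ and $b'\in B$ are the ends of a path on $V(P)$ containing $xy$. The sets $A$ and $B$ lie in opposite parts, and \eqref{mix} gives an edge between them. This yields the required cycle.

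\medskip
Suppose that this cycle is not spanning. As $\Gamma$ is connected, some vertex $w$ of the cycle has a neighbour $u$ outside it. Delete an edge of the cycle at $w$ other than $xy$, and attach $u$ and its partner in the matching. This gives a longer good path, a contradiction. So the cycle is spanning, and deleting $xy$ proves the lemma.
\end{proof}

\subsection{Proof of Theorem~\ref{paths}}

Part (ii) follows by applying (i) in $\Gamma-x'$ to $x$ and a neighbour of $x'$. For (i), let $L$ be the required length.

Split $V(\Gamma)\sm\{x,y\}$ at random into three sets $Z_1,Z_2,Z_3$, so that every vertex has $\Omega(q)$ neighbours in each. Take a longest path that starts at $x$ and continues inside $Z_3$. By Lemma~\ref{rotate}, applied at its other end, it has length at least $ck$ for some constant $c>0$.

If $L\le ck$, follow this path for $L-2\ell-1$ steps, to a vertex $x_1\in X$. Apply Lemma~\ref{explore} to $x_1$ with $Z_1$, and to $y$ with $Z_2$. The two sets reached have size $\Omega(k)$ and lie in opposite parts. By \eqref{mix} they are joined by an edge, and this completes a path of length $L$ from $x$ to $y$.

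If $L>ck$, choose random subsets of $X$ and $Y$ of size $(L+1)/2$, containing $x$ and $y$ respectively. With high probability they induce a graph of minimum degree $\Omega(q)$. This graph inherits \eqref{mix}, so it is well-mixed, and Lemma~\ref{ham} gives the path. \qed

\section{Proof of Theorem~\ref{stability}}\label{sec:stab}

The following statement is used for all three theorems.

\begin{prop}\label{block}
Let $B$ be a $2$-connected graph of girth greater than $2\ell$, and let $z\in V(B)$. Suppose that every vertex other than $z$ has degree at least $d$, and that one of the following holds:
\begin{itemize}
\item[(H1)] $|\cL(B)|\le M(d,2\ell+1)$;
\item[(H2)] $B$ has girth at least $2\ell+2$ and circumference at most $2m$.
\end{itemize}
Then $B-z$ is nearly Moore. Under (H1), either it has type $1$, or it has type $2$ and $B$ is bipartite. Under (H2), it has type $2$ and $B-z$ is bipartite.
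\end{prop}

\begin{proof}
We treat the two hypotheses together.

\step{1. A nearly Moore subgraph.} Apply Proposition~\ref{approx} to $B-z$, which has minimum degree at least $q$. Either hypothesis excludes alternative (i), so we obtain a graph $H$ on $n$ vertices as in (ii). If $H$ is bipartite or (H2) holds, then $H$ is nearly Moore of type $2$. Otherwise $H$ has at least $n-\delta k$ cycle lengths. Then (H1) gives $n\le(1+\delta)k$, and $H$ is nearly Moore of type $1$. Let $\tau$ be the type, so that $n=(\tau\pm\delta)k$.

In every case $H$ has at least $(1-\delta)k$ cycle lengths, all at most $n$. Under (H2) we also have $2m\le n+\delta k$. So under either hypothesis,
\begin{equation}\label{few}
\text{at most $\delta k$ elements of $\cL(B)$ exceed $n$.}
\end{equation}

We also record the following fact.
\begin{itemize}
\item[$(*)$] Under (H1), if $H'\subseteq B$ is bipartite and nearly Moore of type $2$, then no vertex outside $H'$ has neighbours in both parts of $H'$.
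\end{itemize}
Otherwise Lemma~\ref{mixed} and Theorem~\ref{paths} would give cycles of all lengths from $2\ell+2$ to $(2-\delta)k$.

\step{2. Adding vertices.} Fix $\delta_0\ge\eps$, of the form $O(\eps^c)$, such that $n\le(\tau+\delta_0)k$ and $e(H)\ge(\tau/2-\delta_0)qk$. Put $\sigma=\sqrt{\delta_0}$. Starting from $H$, repeatedly add a vertex of $B-z$ with at least $0.9q$ neighbours in the current induced subgraph. Stop when there is no such vertex, or when $\lceil\sigma k\rceil$ vertices have been added.

Every graph in this process has girth at least $2\ell+\tau$. This is clear if $\tau=1$ or (H2) holds. In the remaining case, $(*)$ shows by induction that the graphs are bipartite. So each of them is nearly Moore of type $\tau$.

If $\lceil\sigma k\rceil$ vertices were added, the last graph would have at least $(\tau/2+0.9\sigma-\sigma^2)qk$ edges. By \eqref{edges}, however, its number of edges is at most
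\[\frac\tau2\Bigl(1+\frac\sigma\tau+O(\sigma^2)\Bigr)^{1+1/\ell}qk+O(k)\le\Bigl(\frac\tau2+\frac34\sigma+O(\sigma^2)\Bigr)qk.\]
So the process ends with a nearly Moore graph $H'$ in which every remaining vertex of $B-z$ has fewer than $0.9q$ neighbours.

\step{3. Nothing remains.} Suppose that $R=B-z-V(H')$ is nonempty. Its minimum degree exceeds $q/10$. By Proposition~\ref{approx}, with $\lfloor q/10\rfloor$ in place of $q$, it contains a cycle of length $\Omega(k)$. As $B$ is $2$-connected, two disjoint paths join this cycle to $H'$. Using the longer arc of the cycle, we get a path of length $\Omega(k)$ between distinct vertices $x,y$ of $H'$, with its interior outside $H'$.

By Lemma~\ref{mixed} and Theorem~\ref{paths}, $x$ and $y$ are joined in $H'$ by paths of all lengths of one parity between $2\ell+2$ and $n-\delta k$. Hence $\Omega(k)$ cycle lengths of $B$ exceed $n$, contrary to \eqref{few}. So $H'=B-z$.

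\step{4. Bipartiteness.} If (H1) holds and $\tau=2$, then $H'$ is bipartite by Step 2, and $(*)$ shows that $B$ is bipartite.

Now assume (H2), and suppose that some edge of $H'$ lies inside a part of a maximum bipartite subgraph. By Theorem~\ref{paths}(ii), $H'$ has a cycle $v_0v_1\dots v_{2\ell+2}$ of length $2\ell+3$. Since $H'=B-z$ has minimum degree at least $q$, each set $N_\ell(v)$ in $H'$ has at least $(1-\delta)k$ vertices. Adjacent vertices have disjoint sets $N_\ell$, as there is no odd cycle of length at most $2\ell+1$. But $H'$ has at most $(2+\delta)k$ vertices, so $N_\ell(v_i)$ and $N_\ell(v_{i+2})$ differ in at most $\delta k$ vertices. Therefore $N_\ell(v_0)$ and $N_\ell(v_{2\ell+2})$ intersect. This is impossible, since $v_0$ and $v_{2\ell+2}$ are adjacent.
\end{proof}

To deduce Theorem~\ref{stability}, we may assume $|\cL(G)|\le M(d,2\ell+1)$. Let $B$ be an end-block of $G$. Let $z$ be its cut vertex, or any of its vertices if it has none. Then (H1) holds, and Step 1 gives $|\cL(G)|\ge(1-\delta)k$. The structure of $B$ follows from Proposition~\ref{block} and Lemma~\ref{mixed}(ii).

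For the upper bound on $f$ when $\ell\in\{2,3,5\}$, choose a prime $p\ge d-1$ with $p\sim d$. The incidence graph of a generalized $(\ell+1)$-gon of order $p$ is bipartite with $(2+o(1))d^\ell$ vertices. So it has at most $(1+o(1))d^\ell$ cycle lengths. \qed

\section{Proof of Theorems~\ref{exact} and~\ref{circ}}\label{sec:exact}

Let $B$ and $z$ be as above. If $|\cL(B)|>M(d,2\ell+1)$, then $|\cL(G)|>m-\ell$ and the circumference exceeds $M(d,2\ell+1)$. So for Theorem~\ref{exact}, and for Theorem~\ref{circ} with $g=2\ell+1$, we may assume (H1). For Theorem~\ref{circ} with $g=2\ell+2$, we may assume (H2). Now apply Proposition~\ref{block}.

\step{Case 1: $B-z$ has type $1$.} This occurs only under (H1). Apply Corollary~\ref{pan} to the ends of an edge of $B-z$, and to two neighbours of $z$. This shows that $B$ has cycles of all lengths from $2\ell+2$ to $|V(B)|$.

Let $v$ be at distance exactly $\ell$ from $z$. All vertices at distance less than $\ell$ from $v$ have degree at least $d$. Counting the vertices within distance $\ell$ of $v$ gives $|V(B)|\ge M(d,2\ell+1)$. So the circumference is at least $M(d,2\ell+1)$, and
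\[|\cL(B)|\ge M(d,2\ell+1)-2\ell-1>m-\ell.\]

\step{Case 2: $B-z$ has type $2$.} Here $B$ has girth at least $2\ell+2$, and $B-z$ is bipartite and well-mixed, with parts $X$ and $Y$.

For an edge $uv$ of $B$, let $T(uv)$ be the union of $uv$, the paths of length at most $\ell$ from $u$ that avoid $v$, and the paths of length at most $\ell$ from $v$ that avoid $u$. By the girth condition this is a tree. The \emph{depth} of a vertex is its distance in the tree from $\{u,v\}$. If all vertices of depth less than $\ell$ have degree at least $d$, then each colour class of $T(uv)$ has at least $m$ vertices.

Let $x\in X$ be a neighbour of $z$, and extend $zx$ to a path $zx\dots uv$ of length $\ell+1$. Then $z$ is a leaf of depth $\ell$ in $T(uv)$, and $T(uv)-z$ is a connected subgraph of $B-z$. Therefore $|X|\ge m$ and $|Y|\ge m-1$. The same holds with $X$ and $Y$ exchanged if $z$ has a neighbour in $Y$.

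Suppose that $z$ has neighbours in both parts. Then $|X|,|Y|\ge m$, and Theorem~\ref{paths}(i) gives cycles of all even lengths from $2\ell+2$ to $2m$. It also gives an odd cycle through $z$.

Otherwise, we may assume that all neighbours of $z$ lie in $X$. Then $B$ is bipartite, and both of its parts $X$ and $Y'=Y\cup\{z\}$ have at least $m$ vertices. Theorem~\ref{paths}(i) gives a cycle of length $2\ell+2$. Theorem~\ref{paths}(ii), applied to two neighbours of $z$, gives cycles of all even lengths from $2\ell+4$ to $2\min\{|X|,|Y'|\}$.

In both situations $B$ has at least $m-\ell$ cycle lengths, and its circumference is at least $2m=M(d,2\ell+2)\ge M(d,2\ell+1)$. This proves Theorem~\ref{circ} and the inequality in Theorem~\ref{exact}.

\step{Equality.} Suppose that $|\cL(G)|=m-\ell$. By the above, $B$ is bipartite and one of its parts has exactly $m$ vertices.

Suppose that some $w\ne z$ has degree at least $d+1$. There is at most one path of length at most $\ell$ from $w$ to $z$. Choose a neighbour $v$ of $w$ that is not on such a path. Then $z$ can occur on the side of $v$ in $T(wv)$ only at depth $\ell$. Delete one branch of $T(wv)$ at $w$, other than the branch through $v$, choosing the branch that contains $z$ if there is one.

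In the remaining tree, every vertex of depth less than $\ell$ has degree at least $d$. So each of its colour classes has at least $m$ vertices. The deleted branch has vertices of both colours, because $\ell\ge2$ and all degrees in $B$ are at least $2$. Hence both parts of $B$ have more than $m$ vertices, a contradiction.

So every vertex other than $z$ has degree exactly $d$. Counting the edges of $B$ from each part shows that $d$ divides $\deg_B(z)$. If $\deg_B(z)>d$, then for any neighbour $v$ of $z$, both colour classes of $T(zv)$ have more than $m$ vertices, which is again impossible. Thus $B$ is $d$-regular, with girth at least $2\ell+2$ and $m$ vertices in each part. It is therefore the incidence graph of a generalized $(\ell+1)$-gon of order $q$.

Conversely, the cycle lengths of such a graph are even numbers between $2\ell+2$ and $2m$. There are $m-\ell$ of these, so equality holds. \qed

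\section{Concluding remarks}

\noindent$\bullet$ Some lower bound on $d$ is needed in Theorem~\ref{circ}, since the Petersen graph has circumference $9$ and $M(3,5)=10$. Our threshold is very large and depends on $g$. It would be interesting to know whether a single threshold works for all $g$.

\medskip\noindent$\bullet$ For odd $g$ we do not know whether Theorem~\ref{circ} is asymptotically sharp. For $g\in\{5,7,11\}$, generalized polygons show that it is sharp to within a factor $2+o(1)$. This gap does not affect $f(d,g)$, because a bipartite graph can have only even cycle lengths.

\medskip\noindent$\bullet$ For $\ell\notin\{2,3,5\}$, Theorem~\ref{exact} and \cite{FH} give $f(d,2\ell+1)>m-\ell$ for large $d$. The order of magnitude of $f$ remains open in these cases. By Lemmas~\ref{core} and~\ref{large}, it is closely tied to the existence of dense graphs of the given girth.

\medskip\noindent$\bullet$ The theorem of \cite{SV} assumes only a bound on the average degree. We use the minimum degree already in Lemmas~\ref{core} and~\ref{flow}. For average degree, unbalanced bipartite graphs would have to be taken into account, and we leave that version open.

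\begin{thebibliography}{99}\small
\bibitem{AHL} N. Alon, S. Hoory and N. Linial, The Moore bound for irregular graphs, \emph{Graphs Combin.} 18 (2002).
\bibitem{BKS} I. Ben-Eliezer, M. Krivelevich and B. Sudakov, The size Ramsey number of a directed path, \emph{J. Combin. Theory Ser. B} 102 (2012).
\bibitem{DSS} M. Dinitz, M. Schapira and G. Shahaf, Approximate Moore graphs are good expanders, \emph{J. Combin. Theory Ser. B} 141 (2020).
\bibitem{EM} M. N. Ellingham and D. K. Menser, Girth, minimum degree, and circumference, \emph{J. Graph Theory} 34 (2000).
\bibitem{EFRS} P. Erd\H{o}s, R. J. Faudree, C. C. Rousseau and R. H. Schelp, The number of cycle lengths in graphs of given minimum degree and girth, \emph{Discrete Math.} 200 (1999).
\bibitem{FH} W. Feit and G. Higman, The nonexistence of certain generalized polygons, \emph{J. Algebra} 1 (1964).
\bibitem{FK} L. Friedman and M. Krivelevich, Cycle lengths in expanding graphs, \emph{Combinatorica} 41 (2021).
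\bibitem{GHLM} J. Gao, Q. Huo, C.-H. Liu and J. Ma, A unified proof of conjectures on cycle lengths in graphs, \emph{Int. Math. Res. Not.} (2022); arXiv:1904.08126.
\bibitem{crux} J. Haslegrave, J. Hu, J. Kim, H. Liu, B. Luan and G. Wang, Crux and long cycles in graphs, \emph{SIAM J. Discrete Math.} 36 (2022); arXiv:2107.02061.
\bibitem{HKS} D. Hefetz, M. Krivelevich and T. Szab\'o, Hamilton cycles in highly connected and expanding graphs, \emph{Combinatorica} 29 (2009).
\bibitem{KSV} P. Keevash, B. Sudakov and J. Verstra\"ete, On a conjecture of Erd\H{o}s and Simonovits: even cycles, \emph{Combinatorica} 33 (2013); arXiv:1107.4715.
\bibitem{KSz} J. Koml\'os and E. Szemer\'edi, Topological cliques in graphs II, \emph{Combin. Probab. Comput.} 5 (1996).
\bibitem{KS} M. Krivelevich and B. Sudakov, Sparse pseudo-random graphs are Hamiltonian, \emph{J. Graph Theory} 42 (2003).
\bibitem{LMS} S. Letzter, A. Methuku and B. Sudakov, Nearly Hamilton cycles in sublinear expanders, and applications, preprint (2025).
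\bibitem{LM} H. Liu and R. Montgomery, A solution to Erd\H{o}s and Hajnal's odd cycle problem, \emph{J. Amer. Math. Soc.} 36 (2023).
\bibitem{Ore} O. Ore, On a graph theorem by Dirac, \emph{J. Combin. Theory} 2 (1967).
\bibitem{Posa} L. P\'osa, Hamiltonian circuits in random graphs, \emph{Discrete Math.} 14 (1976).
\bibitem{SV} B. Sudakov and J. Verstra\"ete, Cycle lengths in sparse graphs, \emph{Combinatorica} 28 (2008); arXiv:0707.2117.
\bibitem{Tits} J. Tits, Sur la trialit\'e et certains groupes qui s'en d\'eduisent, \emph{Publ. Math. IH\'ES} 2 (1959).
\bibitem{Zh} C.-Q. Zhang, Circumference and girth, \emph{J. Graph Theory} 13 (1989).
\end{thebibliography}

\end{document}
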